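# A larger inner bound for the cognitive interference channel, and the exact worst-case loss of the known bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an inner bound for the discrete memoryless cognitive interference channel that contains the Cao–Chen and Rini–Tuninetti–Devroye (RTD) regions. On suitable channels it is nearly the full interference-free rectangle, while the RTD region is nearly the time-sharing triangle. The separation persists against any fixed multi-letter extension. We also prove a matching guarantee for all channels, which determines the worst-case ratio of the RTD region to capacity in every direction. The same argument shows that Marton's bound always achieves 3/4 of the sum capacity of a two-receiver broadcast channel, and that 3/4 is best possible.

## 1. Model and previous results

Alphabets are finite and logarithms are to base 2. A cognitive interference channel is a memoryless channel $P(y,z|s,x)$ with independent uniform messages $M_1,M_2$.

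- The primary transmitter sends $S^n(M_1)$, and receiver $Z$ decodes $M_1$, of rate $R_1$.
- The cognitive transmitter sends $X^n(M_1,M_2)$, and receiver $Y$ decodes $M_2$, of rate $R_2$.

Write $\mathcal C(P)$ for the capacity region under average error probability. If $S$ is constant, this is a broadcast channel with private messages.

Cao and Chen [1, Theorems 1 and 2] gave an inner bound combining rate splitting, superposition and binning. The largest previously known single-letter bound is that of Rini, Tuninetti and Devroye [2, Theorem V.1], who show that it contains the region of [1].

**The RTD region** $\mathcal R(P)$ is the closed convex hull of the pairs $(p_0+p_1+p_2,\ q_0+q_1)$ obtained as follows. Choose any law of $(W,U_0,U_1,V,S,X)$ and put $r_0=I(U_0;S|W)$. The numbers $p_i,q_i,r_1,r_2\ge0$ must satisfy

$$
\begin{aligned}
r_1&\ge I(U_1;S|U_0W), &&\text{(1a)}\\
r_1+r_2&\ge I(U_1;SV|U_0W), &&\text{(1b)}\\
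p_0+p_1+q_0+p_2+r_2&\le I(WU_0SV;Z), &&\text{(1c)}\\
p_1+q_0+p_2+r_2&\le I(U_0SV;Z|W), &&\text{(1d)}\\
p_1+p_2+r_2&\le I(SV;Z|U_0W)+r_0, &&\text{(1e)}\\
q_0+p_2+r_2&\le I(U_0V;Z|SW), &&\text{(1f)}\\
p_2+r_2&\le I(V;Z|U_0SW), &&\text{(1g)}\\
p_0+q_0+q_1+r_0+r_1&\le I(WU_0U_1;Y), &&\text{(1h)}\\
q_0+q_1+r_0+r_1&\le I(U_0U_1;Y|W), &&\text{(1i)}\\
q_1+r_1&\le I(U_1;Y|U_0W). &&\text{(1j)}
\end{aligned}
$$

Following [2], one may drop (1c) if $p_0=p_1=p_2=r_2=0$; (1d) if $p_1=p_2=r_2=0$; (1f) if $p_2=r_2=0$; and (1h) if $q_0=q_1=r_0=r_1=0$. The theorem of [2] is that $\mathcal R(P)\subseteq\mathcal C(P)$.

**Marton's region** $\mathcal M(P)$ is achievable for every broadcast channel [3]. It is the closed convex hull of the nonnegative pairs satisfying, for some law of $(W,U,V)$ and the input,

$$
\begin{gathered}
R_1\le I(WV;Z),\qquad R_2\le I(WU;Y),\\
R_1+R_2\le\min\{I(W;Y),I(W;Z)\}+I(U;Y|W)+I(V;Z|W)-I(U;V|W).
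\end{gathered}\tag{2}
$$

Write $\mathcal H(P)$ for the Han–Kobayashi region [4] of the ordinary interference channel, in which $X^n$ depends only on $M_2$.

The extension of $\mathcal R$ to at most $k$ letters is
$$\mathcal R_k(P)=\overline{\operatorname{conv}}\bigcup_{j\le k}\tfrac1j\mathcal R(P^{\otimes j}).$$
Define $\mathcal M_k$ and $\mathcal H_k$ in the same way.

Nair, Xia and Yazdanpanah [5] showed that $\mathcal H_2$ can be larger than $\mathcal H$. Huang, Liu and Liu [6] recently showed that $\mathcal M_2$ can be larger than $\mathcal M$. Their proof is computer-assisted and rests on a gap of order $10^{-6}$ nats. Taking $S$ constant, it also shows that the RTD region is not always the capacity region. These results do not determine how large the loss can be, or whether some fixed number of letters always suffices.

## 2. New results

Let $P^{[t]}$ be the channel obtained by holding both inputs fixed for $t$ uses:
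$$P^{[t]}(y^t,z^t|s,x)=\prod_{i=1}^tP(y_i,z_i|s,x).$$
Unlike $P^{\otimes t}$, it has the same input alphabets as $P$.

**Theorem 1 (inner bound).** The region
$$\mathcal R^*(P)=\overline{\operatorname{conv}}\bigcup_{t\ge1}\tfrac1t\,\mathcal R(P^{[t]})$$
satisfies $\mathcal R(P)\subseteq\mathcal R^*(P)\subseteq\mathcal C(P)$. For each $P$, only finitely many $t$ are needed.

Thus $\mathcal R^*$ uses the same auxiliary distributions as (1) and one extra integer parameter. Its achievability is easy. The main work is to determine how much it gains.

**Theorem 2 (separation).** Let $a\ge3$, $b\ge1$ and $k\ge1$ be integers, and put $\eta=2\log(a+b+1)+9$. There is a channel $P$, in which $Z$ depends only on $S$, with the following properties.

(a) We have
$$[0,b-1]\times[0,a-3]\subseteq\mathcal R^*(P)\subseteq\mathcal C(P)\subseteq[0,b]\times[0,a].$$
The smaller rectangle is achievable even without cognition.

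(b) Every pair in $\mathcal R_k(P)$ or $\mathcal H_k(P)$ satisfies
$$\frac{R_1}{a+b}+\frac{R_2}{a}\le1+\frac{\eta}{a}.$$

(c) If $P$ is regarded as a broadcast channel with input $(S,X)$, every pair in $\mathcal M_k(P)$ satisfies
$$R_1+R_2\le a+b-\frac{ab}{a+b}+\eta .$$

For example, with $a=b=1000$ the new region reaches sum rate 1996, while $\mathcal R_k$, $\mathcal H_k$ and $\mathcal M_k$ all stay below 1531.

The next theorem shows that these losses are asymptotically the largest possible.

**Theorem 3 (guarantee for every channel).** Let $(R_1,R_2)\in\mathcal C(P)$ and put $\kappa=R_1R_2/(R_1+R_2)$, with $\kappa=0$ at the origin. Then
$$(R_1,R_2-\kappa)\in\mathcal R(P).$$
If $P$ is a broadcast channel, both $(R_1,R_2-\kappa)$ and $(R_1-\kappa,R_2)$ lie in $\mathcal M(P)$.

For a region $\mathcal D$, let $\Sigma(\mathcal D)$ be its largest sum rate. For $0<\beta<1$, let
$$\rho_\beta(\mathcal D)=\max\{r:(\beta r,(1-\beta)r)\in\mathcal D\}.$$

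**Corollary 4 (exact worst-case ratios).** Fix $k\ge1$ and $0<\beta<1$. The infima below are over channels for which the denominator is positive.

(i) Over cognitive interference channels,
$$\inf_P\frac{\rho_\beta(\mathcal R_k)}{\rho_\beta(\mathcal C)}=\frac1{1+\beta},\qquad \inf_P\frac{\Sigma(\mathcal R_k)}{\Sigma(\mathcal C)}=\frac34 .$$
Both identities also hold with $\mathcal R^*$ in place of $\mathcal C$.

(ii) Over broadcast channels,
$$\inf_P\frac{\rho_\beta(\mathcal M_k)}{\rho_\beta(\mathcal C)}=1-\beta(1-\beta),\qquad \inf_P\frac{\Sigma(\mathcal M_k)}{\Sigma(\mathcal C)}=\frac34 .$$

(iii) The largest $\theta$ such that $\theta\,\mathcal C(P)\subseteq\mathcal R_k(P)$ for all $P$ is $1/2$, the factor given by time sharing. The same holds for $\mathcal H_k$ and the capacity region of the ordinary interference channel.

In particular, the largest factor by which $\mathcal R^*$ improves on the RTD region is, in every direction, the largest that any inner bound can attain.

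## 3. Proof of Theorem 1

Taking $t=1$ gives $\mathcal R\subseteq\mathcal R^*$. A length-$n$ code for $P^{[t]}$ becomes a length-$nt$ code for $P$, with the same error probability, when each input symbol is sent $t$ times. Hence $\frac1t\mathcal R(P^{[t]})\subseteq\mathcal C(P)$. The capacity region is closed and convex, so $\mathcal R^*\subseteq\mathcal C$.

Let $C_i$ be the largest value of $R_i$ in $\mathcal C(P)$. Theorem 3, proved independently in Section 7, shows that $\mathcal R(P)$ contains the triangle with vertices $(0,0),(C_1,0),(0,C_2)$. If $\min(C_1,C_2)=0$, this is all of $\mathcal C(P)$.

Otherwise, note that achievable sum rates for $P^{[t]}$ are at most $\log(|\mathcal S||\mathcal X|)$. So $\frac1t\mathcal R(P^{[t]})$ lies in the triangle once $t\ge\log(|\mathcal S||\mathcal X|)/\min(C_1,C_2)$. ∎

## 4. The separating channel

Fix $a,b,k$ and put
$$D=a+b,\quad t=kD^2,\quad L=2^t,\quad \lambda=\frac aD,\quad \mu=\frac bD,\quad c=\frac{ab}{D}.$$
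Then $\lambda+\mu=1$, $\mu a=\lambda b=c$, and $c\le\min(a,b,D/4)$.

The input alphabets are $\mathcal S=\mathbb F_2^{tb}$ and $\mathcal X=\mathbb F_2^{t(a-2)}$. For a fixed function $h:\mathcal S\times\mathcal X\to\mathbb F_2^{2t}$, chosen below, put
$$A=(X,h(S,X))\in\mathcal A:=\mathbb F_2^{ta}.$$
At each use, the channel draws independent uniform binary matrices $\Theta$ of size $a\times ta$ and $\Psi$ of size $b\times tb$. Its outputs are
$$Y=(\Theta,\Theta A),\qquad Z=(\Psi,\Psi S).$$

The interference $h(S,X)$ has $2t$ bits, far more than one channel use can convey. If the inputs are held for $t$ uses, however, decoding it costs only two bits per use.

**Proof of Theorem 2(a), for any $h$.** For every input law, $I(SX;Z)\le b$ and $I(SX;Y)\le a$. This gives the outer rectangle.

Now take $S,X$ independent and uniform, and hold them for $t$ uses. The $t$ matrices $\Theta$ stack into a uniform $ta\times ta$ matrix. Its nullity $\nu$ satisfies
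$$\mathbb E\,2^\nu=1+(2^{ta}-1)2^{-ta}<2.$$
Therefore $H(X|Y^t)\le H(A|Y^t)\le\mathbb E\nu<1$, and $I(X;Y^t)\ge t(a-3)$. In the same way, $I(S;Z^t)\ge t(b-1)$.

Apply (1) to $P^{[t]}$ with $U_1=X$ and $W,U_0,V$ constant. Any $p_1\le t(b-1)$ and $q_1\le t(a-3)$ are feasible, with all other rates zero. Since $S$ and $X$ are independent, the same rates are achieved without cognition by treating interference as noise on $P^{[t]}$. ∎

To choose $h$, consider the bipartite graph $G$ on the disjoint union of $\mathcal A$ and $\mathcal S$ whose edges are the pairs $((x,h(s,x)),s)$. The pair $(A,S)$ is always an edge. Let $e(E,F)$ count the edges between $E\subseteq\mathcal A$ and $F\subseteq\mathcal S$.

**Lemma 5.** There is an $h$ such that, for all $E$ and $F$,
$$e(E,F)\le |E||F|/L+D(|E|+|F|).\tag{3}$$

*Proof.* Choose the values of $h$ independently and uniformly. Then $e(E,F)$ is a sum of independent indicators with total mean $|E||F|/L^2$. Hence
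$$\mathbb E\,L^{e(E,F)}\le\exp(|E||F|/L)\le L^{|E||F|/L}.$$
By Markov's inequality, (3) fails for $(E,F)$ with probability at most $L^{-D(|E|+|F|)}$. Since $|\mathcal A|=L^a$ and $|\mathcal S|=L^b$, the sum of these probabilities over nonempty $E,F$ is at most
$$\sum_{i\ge1}L^{(a-D)i}\sum_{j\ge1}L^{(b-D)j}\le(L-1)^{-2}<1.\qquad∎$$

Fix such an $h$.

**Lemma 6.** Let $\pi$ and $\sigma$ be nonnegative weights on $\mathcal A$ and $\mathcal S$, each of total mass at most 1. There is a set $G_0$ of edges such that
$$\sum_{(\alpha,s)\in G_0}\pi(\alpha)\sigma(s)\le\delta:=\frac{2D+1}{L},$$
and the remaining edges can be oriented with every out-degree at most $4D+2$.

*Proof.* Call a vertex *heavy* if its weight exceeds $1/L$. Let $G_0$ consist of the edges with no heavy endpoint. Put
$$E_u=\{\alpha:u<\pi(\alpha)\le1/L\},\qquad F_v=\{s:v<\sigma(s)\le1/L\}.$$
Both $\int_0^{1/L}|E_u|\,du$ and $\int_0^{1/L}|F_v|\,dv$ are at most 1. By (3),
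$$\sum_{G_0}\pi(\alpha)\sigma(s)=\int_0^{1/L}\!\!\int_0^{1/L}e(E_u,F_v)\,du\,dv\le\frac1L+\frac{2D}L .$$

Each side has at most $L$ heavy vertices. So, again by (3), the number of edges of $G\setminus G_0$ between any $E$ and $F$ is at most
$$e(E_{\rm heavy},F)+e(E,F_{\rm heavy})\le(2D+1)(|E|+|F|).$$
Every nonempty induced subgraph of $G\setminus G_0$ therefore has a vertex of degree at most $4D+2$. Orient the edges at that vertex away from it, delete it, and repeat. ∎

## 5. The key inequality

In this section $1\le j\le k$, and $A,S,X,Y,Z$ denote length-$j$ vectors for $P^{\otimes j}$. The variables $(U,V,S,X)$ have an arbitrary joint law and are independent of the channel matrices. Complements of index sets are taken in $[j]=\{1,\dots,j\}$.

**Lemma 7.** There is a set $J\subseteq[j]$, depending on $(U,A)$, such that $\hat A=(J,A_J)$ satisfies
$$I(A;Y|U)\ge H(\hat A|U)+a\,\mathbb E|J^c|-2j.$$
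Likewise, there is a set $K\subseteq[j]$, depending on $(V,S)$, such that $\hat S=(K,S_K)$ satisfies
$$I(S;Z|V)\ge H(\hat S|V)+b\,\mathbb E|K^c|-2j.$$

*Proof.* We prove the first statement; the second has the same proof. We have
$$I(A;Y|U)=\mathbb E\Big[-\log\sum_{\alpha\in\mathcal A^j}p(\alpha|U)\,\mathbf 1\{\Theta_i\alpha_i=\Theta_iA_i\text{ for all }i\}\Big].$$
If $\alpha$ agrees with $A$ exactly on the index set $N$, the indicator has mean $2^{-a|N^c|}$ over the matrices. For fixed $N$, let $p_N(\cdot|u)$ be the conditional law of $A_N$. Jensen's inequality gives
$$I(A;Y|U)\ge\mathbb E\Big[-\log\sum_{N\subseteq[j]}p_N(A_N|U)\,2^{-a|N^c|}\Big].$$
Let $J$ index a largest of the $2^j$ summands, with ties broken by a fixed rule. Then
$$I(A;Y|U)\ge\mathbb E[-\log p_J(A_J|U)]+a\,\mathbb E|J^c|-j.$$
For each $u$, the function $(N,\alpha_N)\mapsto2^{-j}p_N(\alpha_N|u)$ is a probability distribution. Gibbs' inequality gives $H(\hat A|U)\le j+\mathbb E[-\log p_J(A_J|U)]$, which completes the proof. ∎

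**Proposition 8.** For every such joint law,
$$\Phi:=I(U;Y)+I(V;Z)-I(U;V)-\lambda I(A;Y)-\mu I(S;Z)\le j(c+\eta).$$

*Proof.* We use twice the following consequence of the chain rule, valid for all random variables:
$$I(\xi';\zeta')\le I(\xi;\zeta)+H(\xi'|\xi)+H(\zeta'|\zeta).\tag{4}$$

**Step 1: eliminate $U$ and $V$.** The Markov chains $U-A-Y$ and $V-S-Z$ give
$$\Phi=\mu I(A;Y)+\lambda I(S;Z)-I(A;Y|U)-I(S;Z|V)-I(U;V).$$
Take $\hat A,\hat S$ from Lemma 7 and put $m=I(\hat A;\hat S)$. By Lemma 7, (4) and $c\le\min(a,b)$,
$$\Phi\le\mu I(A;Y)+\lambda I(S;Z)-c\,\mathbb E(|J^c|+|K^c|)-m+4j.\tag{5}$$
The first two terms sum to at most $2jc$. If $m\ge jc$, then $\Phi\le j(c+4)$ and we are done. Assume from now on that $m<jc$.

**Step 2: classify the coordinates.** For each $i\in[j]$, apply Lemma 6 to
$$\pi_i(\alpha)=\Pr(i\in J,A_i=\alpha),\qquad\sigma_i(s)=\Pr(i\in K,S_i=s).$$
This gives an edge set $G_{0,i}$ and an orientation of the other edges. Partition $J\cap K$ into three random sets:

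- $i\in N_0$ if $(A_i,S_i)\in G_{0,i}$;
- $i\in N_A$ if this edge is oriented toward $A_i$;
- $i\in N_S$ if this edge is oriented toward $S_i$.

The event $\{i\in N_0\}$ is determined by $(\hat A,\hat S)$. Under the product of the marginal laws of $\hat A$ and $\hat S$, it has probability at most $\delta$. Data processing for relative entropy gives
$$m\ge\Pr(i\in N_0)\log(1/\delta)-1.$$
Since $D\ge4$ and $c\le D/4$,
$$\log(1/\delta)\ge kD^2-D\ge c(kc+1).$$
Together with $m<kc$, this gives $c\Pr(i\in N_0)\le1$. Hence
$$c\,\mathbb E|N_0|\le j.\tag{6}$$

**Step 3: extract an almost common variable.** Define $\Gamma=(\Gamma_1,\dots,\Gamma_j)$ by letting $\Gamma_i$ be the vertex $A_i$ if $i\in N_A$, the vertex $S_i$ if $i\in N_S$, and a dummy symbol $*$ otherwise.

Given $\hat A$, each $\Gamma_i$ has at most $4D+4$ possible values. Indeed, if $i\notin J$ it is $*$. If $i\in J$, it is $*$, or $A_i$, or an out-neighbour of $A_i$. The same count holds given $\hat S$. By (4),
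$$H(\Gamma)=I(\Gamma;\Gamma)\le m+2j\log(4D+4).\tag{7}$$

The triple $(\Gamma,A,S)$ is independent of the matrices. Also, $\Gamma$ determines $N_A$, $N_S$, $A_{N_A}$ and $S_{N_S}$. Therefore
$$I(A;Y)\le H(\Gamma)+a\,\mathbb E(j-|N_A|),\qquad I(S;Z)\le H(\Gamma)+b\,\mathbb E(j-|N_S|).$$
Since $j-|N_A|-|N_S|\le|J^c|+|K^c|+|N_0|$, it follows that
$$\mu I(A;Y)+\lambda I(S;Z)\le H(\Gamma)+jc+c\,\mathbb E(|J^c|+|K^c|+|N_0|).$$
Substituting into (5) and using (6) and (7),
$$\Phi\le jc+2j\log(4D+4)+5j=j(c+\eta).\qquad∎$$

## 6. Proof of Theorem 2(b) and (c)

The claimed inequalities are linear, so it suffices to treat each $P^{\otimes j}$ with $j\le k$. In this section, rates are per $j$ channel uses. For any auxiliary $W$,
$$I(W;Y)\le ja-I(A;Y|W),\qquad I(W;Z)\le jb-I(S;Z|W).\tag{8}$$
Proposition 8 applies conditionally on each value of $W$.

**Marton's region.** Bound the minimum in (2) by $\lambda I(W;Y)+\mu I(W;Z)$. Then (8) and Proposition 8 give
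$$R_1+R_2\le j(\lambda a+\mu b)+j(c+\eta)=j(a+b-c+\eta).$$
This proves (c).

**The RTD region.** We must show $R_2+\lambda R_1\le j(a+\eta)$. If (1h) is dropped, then $R_2=0$, and the claim follows from $R_1\le jb$. So assume that (1h) holds.

Since $Z$ depends only on $S$, (1g) forces $p_2=r_2=0$. Then (1d) gives $p_1\le I(S;Z|W)$, which is also true when (1d) is dropped. Put $U=(U_0,U_1)$. By (1a), $r_0+r_1\ge I(U;S|W)$. Thus (1i) and (1h) imply

$$
\begin{aligned}
R_2&\le I(U;Y|W)-I(U;S|W),\\
R_1+R_2&\le I(WU;Y)-I(U;S|W)+I(S;Z|W).
\end{aligned}\tag{9}
$$

Add $\mu$ times the first inequality to $\lambda$ times the second, and use (8):
$$R_2+\lambda R_1\le\lambda ja+\big[I(U;Y|W)-I(U;S|W)+\lambda I(S;Z|W)-\lambda I(A;Y|W)\big].$$
The bracket is the average over $W$ of $\Phi$ with $V=S$. Hence
$$R_2+\lambda R_1\le j(\lambda a+c+\eta)=j(a+\eta).$$

**The Han–Kobayashi region.** In its standard form [7, Theorem 6.4], every pair in this region satisfies
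$$R_2\le I(X;Y|W_1Q),\qquad R_1+R_2\le I(XW_1;Y|Q)+I(S;Z|W_1W_2Q)$$
for some law $p(q)p(w_1,s|q)p(w_2,x|q)$. On our channel these inequalities imply (9) with $W=(Q,W_1)$ and $U=X$. This completes the proof of (b). ∎

*Remark.* The Cao–Chen region can also be bounded directly. In their code the primary input is generated from their variables $(U_{10},U_{11})$. With $W=U_{10}$ and $U=(V_{20},V_{22})$, this gives $I(U;S|W)\le I(U;U_{11}|W)$. On our channel, the constraints of [1, Theorem 2] then imply (9).

## 7. Proof of Theorem 3

The regions are closed and $\kappa$ is continuous in the rates. By Fano's inequality, it therefore suffices to treat a nonzero pair $(R_1,R_2)$ for which some length-$n$ code has
$$nR_1\le I(M_1;Z^n),\qquad nR_2\le I(M_2;Y^n).$$

Let $Q$ be uniform on $[n]$ and independent of the messages and the channel. Put $(S,X,Y,Z)=(S_Q,X_Q,Y_Q,Z_Q)$ and
$$T=(S,X),\qquad B=(Y^{Q-1},Z_{Q+1}^n),\qquad W_i=(Q,M_i).$$
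Then $(Q,M_1,M_2,B)-T-(Y,Z)$ is a Markov chain. By the Csiszár sum identity [7, §2.3], we may define, for $i=1,2$,
$$\gamma_i=I(Z_{Q+1}^n;Y|W_iY^{Q-1})=I(Y^{Q-1};Z|W_iZ_{Q+1}^n).$$

We claim that

$$
\begin{aligned}
I(B;Y|W_i)&\ge\gamma_i, & I(B;Z|W_i)&\ge\gamma_i,\\
I(W_2B;Y)&\ge R_2+\gamma_2, & I(W_1B;Z)&\ge R_1+\gamma_1,\\
I(T;Z|W_2B)&\ge R_1-\gamma_2, & I(T;Y|W_1B)&\ge R_2-\gamma_1.
\end{aligned}\tag{10}
$$

The first row follows from the chain rule. For the second row,
$$I(W_2B;Y)\ge I(M_2;Y|QY^{Q-1})+\gamma_2=\tfrac1nI(M_2;Y^n)+\gamma_2.$$
For the third row, the Markov chain and the independence of the messages give

$$
\begin{aligned}
\gamma_2+I(T;Z|W_2B)&=I(Y^{Q-1}TM_1;Z|W_2Z_{Q+1}^n)\\
&\ge I(M_1;Z|W_2Z_{Q+1}^n)=\tfrac1nI(M_1;Z^n|M_2)\ge R_1.
\end{aligned}
$$

The right-hand column is symmetric.

Put $\tau=R_1/(R_1+R_2)$, so that $\kappa=\tau R_2=(1-\tau)R_1$. Choose the auxiliaries using an independent coin:

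- With probability $\tau$, take $W=(1,W_2,B)$ and $V=T$, with $U_0,U_1$ constant.
- With probability $1-\tau$, take $W=(2,W_1)$, $U_0=B$ and $U_1=T$, with $V$ constant.

In the second case $S$ is a function of $W$. So in both cases $(U_0,U_1)$ is independent of $(S,V)$ given $W$. Thus $r_0=0$, and (1a) and (1b) hold with $r_1=r_2=0$.

Set $p_2=0$ and

$$
\begin{aligned}
p_0&=\kappa+\tau\min(\gamma_2,R_1), & p_1&=\tau(R_1-\gamma_2)^+,\\
q_0&=(1-\tau)\min(\gamma_1,R_2), & q_1&=(1-\tau)(R_2-\gamma_1)^+.
\end{aligned}
$$

Then $p_0+p_1=R_1$ and $q_0+q_1=R_2-\kappa$. Averaging (10) over the coin gives

$$
\begin{aligned}
p_0+q_0\le\kappa+\tau\gamma_2+(1-\tau)\gamma_1&\le\min\{I(WU_0;Y),I(WU_0;Z)\},\\
q_0&\le\min\{I(U_0;Y|W),I(U_0;Z|W)\},\\
p_1&\le I(SV;Z|WU_0),\\
q_1&\le I(U_1;Y|WU_0).
\end{aligned}\tag{11}
$$

Constraints (1c)–(1e) and (1h)–(1j) follow from (11) by the chain rule, and (1g) is trivial. Conditional independence gives $I(U_0;Z|W)\le I(U_0;Z|SW)$, which proves (1f). Hence $(R_1,R_2-\kappa)\in\mathcal R(P)$.

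If $S$ is constant, (11) implies (2) for the pair $(R_1,R_2-\kappa)$, with common auxiliary $(W,U_0)$ and private auxiliaries $U_1,V$. Exchanging the receivers gives $(R_1-\kappa,R_2)\in\mathcal M(P)$. ∎

## 8. Proof of Corollary 4

**Lower bounds.** Let $(R_1,R_2)=(\beta r,(1-\beta)r)$ lie in $\mathcal C(P)$. Then $\kappa=\beta R_2$. Theorem 3 puts both $(R_1,R_2-\kappa)$ and $(0,R_2)$ in $\mathcal R(P)$. Their convex combination with weight $1/(1+\beta)$ on the first point is $(R_1,R_2)/(1+\beta)$.

For a broadcast channel, combine $(R_1-\kappa,R_2)$ and $(R_1,R_2-\kappa)$ with weights $\beta$ and $1-\beta$. The result is $(1-\beta(1-\beta))(R_1,R_2)$.

The sum-rate bounds follow from $\kappa\le(R_1+R_2)/4$. Time sharing between the two single-user points gives the factor $1/2$ in (iii). Since $\mathcal R^*\subseteq\mathcal C$, the lower bounds in (i) also hold with $\mathcal R^*$ in the denominator.

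**Upper bounds.** Apply Theorem 2 with $a,b\to\infty$ and $b/D\to\beta$, where $D=a+b$. Then $\eta=o(a)$.

By part (a), $\rho_\beta\ge(1-o(1))D$ for $\mathcal R^*$, and hence also for the cognitive and broadcast capacity regions. Parts (b) and (c) give
$$\rho_\beta(\mathcal R_k)\le\frac{(1+o(1))D}{1+\beta},\qquad \rho_\beta(\mathcal M_k)\le(1-\beta(1-\beta)+o(1))D.$$

For sum rates, take $a=b\to\infty$. Then $\Sigma(\mathcal R^*)\ge2a-4$. Part (c), and part (b) together with $R_1\le b$, bound $\Sigma(\mathcal M_k)$ and $\Sigma(\mathcal R_k)$ by $3a/2+\eta$.

For (iii), take $b=a^2\to\infty$. If $\theta(b-1,a-3)$ satisfies the inequality in (b), then $\theta\le1/2+o(1)$. ∎

## 9. Scope and credit for methods

We do not claim that $\mathcal R^*$ is the capacity region of every channel. The separating channels have large alphabets and depend on $k$, and $h$ is obtained by the probabilistic method. We do not decide whether a single channel defeats all finite-letter extensions at once.

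Lemma 5 is a random-function argument of the kind used for two-source extractors [8]. Lemma 7 uses the collision calculation from universal hashing [9]. Replacing the minimum in (2) by a weighted average follows [10]. Section 7 uses the standard converse auxiliaries and randomized time division, as in [11].
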